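# Markov representatives of Wasserstein curves over arbitrary Polish metric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Boubel and Juillet proved that every curve of finite energy in $\mathcal P_2(\mathbb R)$ is the family of marginals of a Markov process of minimal action. They asked whether this holds in higher dimension and in geodesic spaces. We prove it in $\mathcal P_p(E)$ for every complete separable metric space $E$ and every $1<p<\infty$. The Markov process is a limit of the usual discrete interpolations along suitable nested partitions. We also show that their uniqueness statement fails in the plane. The main tool is a new Markov selection theorem that preserves all one-time marginals. It also yields Kellerer's theorem in $\mathbb R^d$ for the natural filtration, and a Markov superposition principle without uniqueness assumptions.

## 1. Introduction

### 1.1 Setting

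Let $(E,\mathsf d)$ be a complete separable metric space and $\mathcal C=C([0,1],E)$. Write $X_t$ for the coordinate process and $\mathcal F_J=\sigma(X_t:t\in J)$. As in [BJ2], a law $P$ is **Markov** if
$$\mathbb E_P[g(X_u)\mid\mathcal F_{[0,t]}]=\mathbb E_P[g(X_u)\mid X_t]\qquad\text{for all }t\le u\text{ and all bounded Borel }g.\tag{1}$$

Fix $1<p<\infty$. The energy on $[s,t]$ of a curve $\gamma$ in a metric space is
$$\mathcal E_{s,t}(\gamma)=\sup_{s=r_0<\dots<r_m=t}\ \sum_i\frac{\mathsf d(\gamma(r_i),\gamma(r_{i+1}))^p}{(r_{i+1}-r_i)^{p-1}}.$$
It is lower semicontinuous and additive over adjacent intervals. It is finite exactly on $AC^p$ curves, where it equals $\int_s^t|\dot\gamma|^p$. Put $\mathcal E=\mathcal E_{0,1}$.

Let $\mu=(\mu_t)_{t\in[0,1]}$ be a curve of finite energy in $(\mathcal P_p(E),W_p)$. Every law $\Gamma$ on $\mathcal C$ with marginals $\mu_t$ satisfies $\int\mathcal E_{s,t}\,d\Gamma\ge\mathcal E_{s,t}(\mu)$. We call $\Gamma$ a **minimal representative** of $\mu$ if $\int\mathcal E\,d\Gamma=\mathcal E(\mu)$. By additivity, equality then holds on every subinterval.

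### 1.2 Previously known results

Minimal representatives always exist. This is due to Ambrosio, Gigli and Savaré [AGS] in $\mathbb R^d$, and to Lisini [Li] for general $E$.

Boubel and Juillet [BJ2], building on [BJ1], proved that a *Markov* minimal representative exists when $E=\mathbb R$ and $p=2$. It is the only Markov limit of quantile processes made Markov at finitely many times. It is also the only Markov limit of piecewise displacement interpolations. Their proof uses the order of $\mathbb R$. In [BJ2, §5(a)] they ask whether existence and uniqueness of a Markov limit extend to higher dimension and to geodesic spaces.

The later results I know of all require additional structure:

- Ley [Le] treats Gaussian processes.
- Pitcho [P1] obtains Markov limits of successive Markovianisations in locally compact spaces, under a regularity hypothesis that he verifies for translation-invariant laws. In [P2] he treats vector fields that are singular over a countable set of times.
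- Beznea, Cîmpean and Röckner [BCR] construct strong Markov superposition solutions of Fokker–Planck equations, under hypotheses that include a restricted uniqueness assumption.
- Athreya, Borkar and Gadhiwala [ABG] construct Markov processes with given marginals under conditions on the generator or on relative entropy.

The basic difficulty is that weak limits of Markov laws need not be Markov.

### 1.3 New results

An **interpolation rule** for $\mu$ is any family $(\Lambda_{s,t})_{s<t}$ in which $\Lambda_{s,t}$ is a law on $C([s,t],E)$ with endpoint marginals $\mu_s,\mu_t$ and
$$\int\mathcal E_{s,t}\,d\Lambda_{s,t}\le\mathcal E_{s,t}(\mu).$$
For a partition $R=\{0=r_0<\dots<r_m=1\}$, let $\Lambda_R$ be the law on $\mathcal C$ that restricts to $\Lambda_{r_i,r_{i+1}}$ on each $[r_i,r_{i+1}]$, and under which the past and future of each $r_i$ are conditionally independent given $X_{r_i}$. There are two main examples.

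1. The $\Lambda_{s,t}$ are the restrictions of a minimal representative $\Gamma$. Then $\Lambda_R$ is the law $\Gamma_{[R]}$ of [BJ2], "$\Gamma$ made Markov at the times of $R$". By Lisini's theorem such a rule always exists.
2. The space $E$ is geodesic, and $\Lambda_{s,t}$ is a law on constant-speed geodesics whose endpoints are optimally coupled. Then $\Lambda_R$ is a piecewise displacement interpolation. In $\mathbb R^d$ with $p=2$, these laws form the set $\mathfrak{Disp}_R$ of [BJ2].

**Theorem A.** *Let $E$ be a complete separable metric space, let $1<p<\infty$, and let $\mu$ be a curve of finite energy in $\mathcal P_p(E)$. Then $\mu$ has a Markov minimal representative.*

*More precisely, for every interpolation rule $\Lambda$ there are partitions $R_1\subset R_2\subset\cdots$ with dense union such that $\Lambda_{R_n}$ converges weakly in $\mathcal P(\mathcal C)$ to a Markov minimal representative of $\mu$.*

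The existence part of the Main Theorem of [BJ2] is the case $E=\mathbb R$, $p=2$, with the rule given by the quantile process. The uniqueness part does not extend.

**Theorem B.** *There is a curve of finite energy in $\mathcal P_2(\mathbb R^2)$ with two distinct Markov minimal representatives $\Gamma^0,\Gamma^1$, all of whose two-time marginals are optimal couplings. For every sequence of partitions $R_n$ with mesh tending to $0$, each $\Gamma^i$ is a limit of elements of $\mathfrak{Disp}_{R_n}$.*

Theorems A and B together answer [BJ2, §5(a)].

We now state the selection theorem. Let $\mu=(\mu_t)_{t\in[0,1]}$ be any family of Borel probability measures on $E$. Let $\Pi(\mu)$ be the set of laws on $E^{[0,1]}$ with these marginals, with the topology of weak convergence of finite-dimensional distributions.

For $P,Q\in\Pi(\mu)$ and $r\in[0,1]$, the **gluing** $P\otimes_rQ\in\Pi(\mu)$ agrees with $P$ on $\mathcal F_{[0,r]}$ and with $Q$ on $\mathcal F_{[r,1]}$, and makes these two $\sigma$-fields conditionally independent given $X_r$. A set $K\subset\Pi(\mu)$ is **stable** if $P\otimes_rQ\in K$ for all $P,Q\in K$ and all $r$.

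**Theorem C (Markov selection with prescribed marginals).** *Let $K\subset\Pi(\mu)$ be nonempty, closed and stable. Suppose that*
$$\lim_{h\downarrow0}\ \sup_{P\in K}\ \sup_{|t-s|\le h}\mathbb E_P[\mathsf d(X_s,X_t)\wedge1]=0.\tag{2}$$
*Then $K$ contains a Markov law.*

Krylov's classical selection [SV, Ch. 12] does not preserve a prescribed family of marginals. The compactness arguments of Kellerer [Ke] and of [BJ1] do preserve them, but they need special classes of kernels, Lipschitz or increasing, on which gluing is jointly continuous. We use only separate continuity, which always holds. The idea of combining separate continuity with a minimal compact set is borrowed from the Ellis–Numakura lemma on compact semigroups [El].

All our results concern property (1); no strong Markov property is claimed. In Theorem A one cannot replace $\mathcal F_{[0,t]}$ by the right-continuous filtration. Indeed, the only continuous process with marginals $\frac12(\delta_{-t}+\delta_t)$ is $X_t=\pm t$, and its sign is known at time $0+$.

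## 2. Gluing

**Lemma 1.** *The space $\Pi(\mu)$ is compact Hausdorff. For bounded Borel functions $f_i$, the maps $P\mapsto\mathbb E_P[\prod_{i=1}^nf_i(X_{t_i})]$ are continuous, and they generate the topology.*

*Proof.* For finite $S\subset[0,1]$, the couplings of $(\mu_t)_{t\in S}$ form a compact set by Prokhorov's theorem. By Kolmogorov's theorem, $\Pi(\mu)$ is the projective limit of these sets, so it is compact Hausdorff.

Approximate each $f_i$ in $L^1(\mu_{t_i})$ by continuous functions with the same bound. The resulting error in the expectation is uniform in $P$, because the marginals are fixed. So the maps are continuous. They separate the points of a compact space, so they generate its topology. ∎

The law $S=P\otimes_rQ$ is constructed on finite sets of times containing $r$ by disintegrating over $X_r$, and then by Kolmogorov's theorem. Let $A$ be bounded and $\mathcal F_{[0,r]}$-measurable, and let $B$ be bounded and $\mathcal F_{[r,1]}$-measurable. Put $P^A(x)=\mathbb E_P[A\mid X_r=x]$ and $Q^B(x)=\mathbb E_Q[B\mid X_r=x]$. Then
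$$\mathbb E_S[AB]=\mathbb E_P[A\,Q^B(X_r)]=\mathbb E_Q[P^A(X_r)\,B].\tag{3}$$

**Lemma 2.** *The map $(P,Q)\mapsto S=P\otimes_rQ$ is continuous in each variable separately. If $Y$ is $\mathcal F_{[r,1]}$-measurable and $Q$-integrable, then*
$$\mathbb E_S[Y\mid\mathcal F_{[s,t]}]=\begin{cases}\mathbb E_Q[Y\mid\mathcal F_{[r,t]}],&s\le r\le t,\\[2pt]\mathbb E_P[Q^Y(X_r)\mid\mathcal F_{[s,t]}],&s\le t\le r.\end{cases}\tag{4}$$

*Proof.* In (3), take for $A$ and $B$ products of bounded functions of single coordinates. By Lemma 1, the middle expression is continuous in $P$ and the last is continuous in $Q$. This proves separate continuity.

It suffices to prove (4) for bounded $Y$. The second line is immediate from (3). For the first, let $Y'=\mathbb E_Q[Y\mid\mathcal F_{[r,t]}]$. Let $A$ and $B$ be bounded and measurable for $\mathcal F_{[s,r]}$ and $\mathcal F_{[r,t]}$ respectively. Then
$$\mathbb E_S[ABY]=\mathbb E_Q[P^A(X_r)BY]=\mathbb E_Q[P^A(X_r)BY']=\mathbb E_S[ABY'].$$
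Such products $AB$ generate $\mathcal F_{[s,t]}$. ∎

A **test** is a pair $\theta=(u,g)$ with $u\in[0,1]$ and $g$ bounded Borel. For $s\le t\le u$ define the **defect**
$$\delta^\theta_{s,t}(P)=\big\|\mathbb E_P[g(X_u)\mid\mathcal F_{[s,t]}]-\mathbb E_P[g(X_u)\mid X_t]\big\|^2_{L^2(P)}.$$
It equals the difference of the squared norms of the two conditional expectations. Hence it is nonincreasing in $s$ and vanishes at $s=t$. It depends only on the restriction of $P$ to $\mathcal F_{[s,u]}$. A law is Markov exactly when all its defects vanish.

For $r\le u$ define the test
$$\theta_{r,Q}=\big(r,\ \mathbb E_Q[g(X_u)\mid X_r=\cdot\,]\big),$$
using a bounded Borel version. By (4),
$$\delta^\theta_{s,t}(P\otimes_rQ)=\begin{cases}\delta^\theta_{r,t}(Q),&s\le r\le t\le u,\\[2pt]\delta^{\theta_{r,Q}}_{s,t}(P),&s\le t\le r\le u,\\[2pt]\delta^\theta_{s,t}(P),&s\le t\le u\le r.\end{cases}\tag{5}$$

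## 3. Proof of Theorem C

By compactness, the intersection of a chain of nonempty closed stable sets is nonempty, closed and stable. By Zorn's lemma we may therefore assume that **$K$ is minimal** among nonempty closed stable sets. Condition (2) is inherited. In particular, every law in $K$ is continuous in probability.

For a finite set $F$ of tests and $\varepsilon>0$, let
$$G(F,\varepsilon)=\{P\in K:\ \delta^\theta_{0,t}(P)\le\varepsilon\ \text{ for all }\theta=(u,g)\in F\text{ and all }t\le u\}.$$
We show that these sets are nonempty, then that they are dense, and then apply Baire's theorem.

### Step 1. $G(F,\varepsilon)$ is nonempty.

We work backwards in time. Errors do not accumulate, because gluing at $r$ resets the defect at $r$ to zero.

Call $(r,Q)\in[0,1]\times K$ *admissible* if
$$\delta^\theta_{r,t}(Q)\le\varepsilon\qquad\text{whenever }\theta=(u,g)\in F\text{ and }r\le t\le u.$$
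Every pair $(1,Q)$ is admissible. We need an admissible pair with $r=0$. Say that $(r',Q')$ *extends* $(r,Q)$ if $r'\le r$ and $Q'=Q$ on $\mathcal F_{[r,1]}$. This relation is reflexive and transitive.

*(a) An admissible pair $(r,Q)$ with $r>0$ has an admissible extension $(r',Q')$ with $r'<r$.*

Put $Q'=Q\otimes_rQ\in K$. For each $\theta=(u,g)\in F$ with $u\ge r$, write $\theta_{r,Q}=(r,g_\theta)$. Choose a bounded continuous $h_\theta$ with $\|g_\theta-h_\theta\|_{L^2(\mu_r)}<\sqrt\varepsilon$. By continuity in probability there is $r'\in[0,r)$ such that, for all these $\theta$,
$$\|g_\theta(X_r)-h_\theta(X_t)\|^2_{L^2(Q)}\le\varepsilon\qquad(r'\le t\le r).$$
We also take $r'$ so close to $r$ that no test of $F$ has its time in $[r',r)$. Then only the tests with $u\ge r$ need checking.

For $r\le t\le u$, (5) gives $\delta^\theta_{r',t}(Q')=\delta^\theta_{r,t}(Q)\le\varepsilon$. For $r'\le t\le r$, it gives
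$$\delta^\theta_{r',t}(Q')=\delta^{(r,g_\theta)}_{r',t}(Q)\le\big\|g_\theta(X_r)-\mathbb E_Q[g_\theta(X_r)\mid X_t]\big\|^2_{L^2(Q)}\le\|g_\theta(X_r)-h_\theta(X_t)\|^2_{L^2(Q)}\le\varepsilon.$$

*(b) A sequence $(r_n,Q_n)$ of admissible pairs, each extending the previous one, has a common admissible extension $(r,Q)$ with $r=\lim r_n$.*

Let $Q\in K$ be a cluster point of $(Q_n)$. The laws that agree with $Q_n$ on $\mathcal F_{[r_n,1]}$ form a closed set containing every $Q_m$ with $m\ge n$. So $(r,Q)$ extends each $(r_n,Q_n)$.

Let $\theta=(u,g)\in F$ and $r<t\le u$. For large $n$ we have $\delta^\theta_{r_n,t}(Q)=\delta^\theta_{r_n,t}(Q_n)\le\varepsilon$. Since $X_{r_n}\to X_r$ in probability, the $\sigma$-fields $\mathcal F_{[r_n,t]}$ increase to $\mathcal F_{[r,t]}$ up to $Q$-null sets. Martingale convergence gives $\delta^\theta_{r,t}(Q)\le\varepsilon$. For $t=r$ the defect is zero.

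*(c) Conclusion.* Start from any admissible pair $(r_1,Q_1)$. Given $(r_n,Q_n)$, let $m_n$ be the infimum of $r'$ over its admissible extensions $(r',Q')$. Choose an admissible extension with $r_{n+1}\le m_n+1/n$. Let $(r,Q)$ be given by (b).

Any admissible extension $(r',Q')$ of $(r,Q)$ extends every $(r_n,Q_n)$. Hence $r'\ge m_n\ge r-1/n$ for all $n$, so $r'=r$. By (a), $r=0$.

### Step 2. $G(F,\varepsilon)$ is dense in $K$.

Let
$$L=\bigcap_{F,\varepsilon}\overline{G(F,\varepsilon)}.$$
The sets in this intersection are nonempty, compact and directed downwards. So $L$ is a nonempty closed subset of $K$. We show that $L$ is stable. Minimality then gives $L=K$, which is the claim.

Fix $P,Q\in L$, $r\in[0,1]$, a finite set $F$ and $\varepsilon>0$. Take any $Q'\in G(F,\varepsilon)$ and form the finite set
$$F'=F\cup\{\theta_{r,Q'}:\ \theta=(u,g)\in F,\ u\ge r\}.$$
The three cases of (5), together with $\delta^\theta_{r,t}(Q')\le\delta^\theta_{0,t}(Q')$, show that
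$$P'\otimes_rQ'\in G(F,\varepsilon)\qquad\text{for every }P'\in G(F',\varepsilon).$$
Since $P\in\overline{G(F',\varepsilon)}$, continuity in the first variable gives $P\otimes_rQ'\in\overline{G(F,\varepsilon)}$.

This holds for every $Q'\in G(F,\varepsilon)$, and $Q\in\overline{G(F,\varepsilon)}$. Continuity in the second variable gives $P\otimes_rQ\in\overline{G(F,\varepsilon)}$. As $F$ and $\varepsilon$ were arbitrary, $P\otimes_rQ\in L$.

### Step 3. A generic element of $K$ is Markov.

Fix a test $\theta=(u,g)$ with $g$ continuous. For $t\le u$ put
$$\alpha_t(P)=\|\mathbb E_P[g(X_u)\mid X_t]\|^2_{L^2(P)},\qquad\beta_t(P)=\|\mathbb E_P[g(X_u)\mid\mathcal F_{[0,t]}]\|^2_{L^2(P)}.$$
Then $\delta^\theta_{0,t}=\beta_t-\alpha_t$, and $\beta_t$ is nondecreasing in $t$. By density in $L^2$,
$$\alpha_t(P)=\sup_h\mathbb E_P[2g(X_u)h(X_t)-h(X_t)^2],\qquad\beta_t(P)=\sup_H\mathbb E_P[2g(X_u)H-H^2].$$
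Here $h$ ranges over bounded Lipschitz functions, and $H$ over bounded continuous functions of finitely many coordinates in $[0,t]$.

Thus $\beta_t$ is lower semicontinuous on $K$. Each expectation in the formula for $\alpha_t$ is continuous in $P$. By (2) it is also continuous in $t$, uniformly in $P$. Hence $(P,t)\mapsto\alpha_t(P)$ is *jointly* lower semicontinuous.

For rational $s\in[0,u]$ and rationals $c<c'$, put
$$O=\{P\in K:\beta_s(P)>c'\},\qquad Z=\{P\in K:\alpha_t(P)\le c\text{ for some }t\in[s,u]\}.$$
The set $O$ is open. The set $Z$ is closed, because it is the projection of a compact subset of $K\times[s,u]$.

If $P\in O\cap Z$, then $\delta^\theta_{0,t}(P)>c'-c$ for some $t$. So $O\cap Z$ misses the dense set $G(\{\theta\},c'-c)$. It follows that $O\cap Z$ is nowhere dense: if a nonempty open set $V$ lay in its closure, then $V\cap O$ would be a nonempty open subset of $O\cap Z$.

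Let $P$ lie outside these countably many nowhere dense sets. Then $\beta_s(P)\le\alpha_t(P)$ for **every** $t\le u$ and every rational $s\le t$. For $t>0$, let $s\uparrow t$. Continuity in probability and martingale convergence give $\beta_s(P)\to\beta_t(P)$. Thus $\delta^\theta_{0,t}(P)=0$ for all $t\le u$, the case $t=0$ being trivial.

Now let $u$ range over the rationals in $[0,1]$. Let $g$ range over a countable family of bounded continuous functions that is closed under products and generates the Borel $\sigma$-field. A compact Hausdorff space is a Baire space, so some $P\in K$ satisfies (1) for all these $(u,g)$ and all $t\le u$.

By the monotone class theorem, (1) holds for rational $u$ and all bounded Borel $g$. For irrational $u$ and bounded continuous $g$, it follows by taking rationals $u_n\downarrow u$, since $g(X_{u_n})\to g(X_u)$ in $L^2(P)$. A second application of the monotone class theorem shows that $P$ is Markov. ∎

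## 4. Proof of Theorem A

Fix an interpolation rule $\Lambda$ and put $e=\mathcal E(\mu)$. By additivity, $\int\mathcal E\,d\Lambda_R\le e$ for every partition $R$. Hence
$$\mathbb E_{\Lambda_R}[\mathsf d(X_s,X_t)]\le e^{1/p}|t-s|^{1-1/p}.\tag{6}$$

**A stable set of limits.** Let $C_R$ be the set of $P\in\Pi(\mu)$ under which $(X_r)_{r\in R}$ has the same law as under $\Lambda_R$. This law is the Markov chain whose consecutive pairs are distributed as the endpoints of $\Lambda_{r_i,r_{i+1}}$. The set $C_R$ is nonempty, since the other coordinates may be taken independent. Put
$$K_R=\overline{\bigcup_{R'\supset R}C_{R'}},\qquad K=\bigcap_RK_R.$$
By compactness, $K$ is nonempty and closed.

If $s,t\in R$, then (6) gives $\mathbb E_P[\mathsf d(X_s,X_t)\wedge1]\le e^{1/p}|t-s|^{1-1/p}$ for all $P\in K_R$. So $K$ satisfies (2).

To check stability, fix $r$ and a partition $R\ni r$. If $P\in C_{R'}$ and $Q\in C_{R''}$ with $R',R''\supset R$, then
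$$P\otimes_rQ\in C_{R'''},\qquad R'''=(R'\cap[0,r])\cup(R''\cap[r,1])\supset R.$$
Taking closures in one variable and then in the other gives $K_R\otimes_rK_R\subset K_R$. Since $K=\bigcap_{R\ni r}K_R$, the set $K$ is stable.

By Theorem C there is a Markov law $P\in K$.

**Choice of the partitions.** Start from $R_0=\{0,1\}$. Given $R_{n-1}$, put $S_n=R_{n-1}\cup\{k/n:0\le k\le n\}$. Since $P\in K_{S_n}$, there is a partition $R_n\supset S_n$ such that the laws of $(X_t)_{t\in S_n}$ under $\Lambda_{R_n}$ and under $P$ are within Prokhorov distance $1/n$. We use the maximum metric on $E^{S_n}$, so coordinate projections do not increase this distance.

The partitions $R_n$ are nested, and $D=\bigcup_nR_n$ is dense. The finite-dimensional distributions of $\Lambda_{R_n}$ at times in $D$ converge to those of $P$.

**Convergence in $\mathcal P(\mathcal C)$.** Write $D=\{t_1,t_2,\dots\}$ and fix $\eta>0$. The time-$t_j$ marginal of $\Lambda_{R_n}$ equals $\mu_{t_j}$ for all but finitely many $n$. So there are compact sets $E_j\subset E$ with $\Lambda_{R_n}(X_{t_j}\notin E_j)\le\eta2^{-j}$ for all $n$. The set
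$$\{\gamma\in\mathcal C:\ \mathcal E(\gamma)\le(e+1)/\eta,\ \ \gamma(t_j)\in E_j\text{ for all }j\}$$
has $\Lambda_{R_n}$-measure at least $1-2\eta$. It is closed and equicontinuous. Since $D$ is dense, its values at any fixed time form a totally bounded set. As $E$ is complete, the set is compact by the Arzelà–Ascoli theorem. Thus $(\Lambda_{R_n})$ is tight.

Any limit point $\Gamma$ has the same finite-dimensional distributions as $P$ at times in $D$. Both laws are continuous in probability, so this holds at all times. The limit point is therefore unique, and $\Lambda_{R_n}\to\Gamma$. Like $P$, the law $\Gamma$ is Markov and has marginals $\mu_t$. Lower semicontinuity gives $\int\mathcal E\,d\Gamma\le e$, so $\Gamma$ is minimal. ∎

## 5. Proof of Theorem B

We start from the example in [BJ2] of a stream passing through an atom, and bend the stream by a right angle at the atom. Passing through the atom and exchanging mass with it then have the same transport cost.

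For random times $0\le\sigma\le\tau\le\infty$, define
$$X_t=\big(-(\sigma-t)^+,\ (t-\tau)^+\big)\in\mathbb R^2.$$
The particle reaches the origin at time $\sigma$ and leaves it at time $\tau$. Its path is 1-Lipschitz. Let $\sigma$ have law $\frac12\delta_0+\frac12\mathrm{Leb}_{[0,1]}$, and define two laws of $X$:

- Under $\Gamma^0$, $\tau=\sigma$ if $\sigma>0$, and $\tau=\infty$ if $\sigma=0$.
- Under $\Gamma^1$, $\tau=\sigma+\xi$, where $\xi$ is exponential of mean 1 and independent of $\sigma$.

These laws differ: the constant path has mass $1/2$ under $\Gamma^0$ and $\frac12\exp(-1)$ under $\Gamma^1$.

*Marginals.* In both cases $\tau$ has density $1/2$ on $[0,1]$. For $\Gamma^1$ this is the identity $\frac12\exp(-t)+\frac12\int_0^t\exp(s-t)\,ds=\frac12$. At most one coordinate of $X_t$ is nonzero. So both laws have the marginals
$$\mu_t=\tfrac12\mathcal H^1|_{[t-1,0]\times\{0\}}+\tfrac12\delta_{(0,0)}+\tfrac12\mathcal H^1|_{\{0\}\times[0,t]}.$$

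*Optimality.* The first coordinates of $X_s$ and $X_t$ are nonincreasing functions of $\sigma$. The second coordinates are nonincreasing functions of $\tau$. Each coordinate is thus coupled monotonically, hence optimally. The quadratic cost is the sum of the two coordinate costs, so
$$\mathbb E|X_t-X_s|^2=W_2(\mu_s,\mu_t)^2.$$
Divide by $t-s$, sum over dyadic partitions and apply monotone convergence. This gives $\int\mathcal E\,d\Gamma^i=\mathcal E(\mu)\le1$.

*Markov property.* Under $\Gamma^0$, for fixed $t$, the whole path is almost surely a function of $X_t$, because $\{X_t=0\}=\{\sigma=0\}$ almost surely. Under $\Gamma^1$, condition on the past up to time $t$.

- On $\{t<\sigma\}$, the position determines $\sigma$, and $\xi$ is still exponential.
- On $\{\sigma\le t\le\tau\}$, the remaining waiting time is exponential of mean 1.
- On $\{\tau<t\}$, the position determines the future.

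The position $X_t$ determines which case occurs. So both laws are Markov.

*Approximation.* By optimality and the Markov property, the piecewise linear interpolation of $\Gamma^i$ along any partition $R$ belongs to $\mathfrak{Disp}_R$. It converges to $\Gamma^i$ as the mesh tends to $0$, since the paths are 1-Lipschitz. ∎

## 6. Further consequences of Theorem C

### 6.1 Rectifiable curves, including $p=1$ and $p=\infty$

**Corollary D.** *Let $1\le p\le\infty$, and let $\mu$ be a $W_p$-continuous curve of finite length. Write $\ell(s,t)$ for its length on $[s,t]$. There is a Markov process with marginals $\mu_t$ such that $\|\mathsf d(X_s,X_t)\|_{L^p}\le\ell(s,t)$ for all $s<t$.*

*Proof.* Let $K\subset\Pi(\mu)$ be defined by these inequalities. Each is a closed condition, by lower semicontinuity. Any finite number of them are satisfied by a chain of optimal couplings, so $K\neq\emptyset$ by compactness. The triangle inequality and the additivity of $\ell$ give stability. The continuity of $\ell$ gives (2). Apply Theorem C. ∎

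### 6.2 Kellerer's theorem in every dimension

Kellerer [Ke] proved that every family of laws on $\mathbb R$ that increases in convex order is the family of marginals of a Markov martingale. In $\mathbb R^d$, Hirsch and Roynette [HR] obtained a martingale without the Markov property. Pammer, Robinson and Schachermayer [PRS] obtained a strong Markov martingale after Gaussian regularization of the marginals.

The paper [PRS] also gives counterexamples in $\mathbb R^4$ without that regularization. They concern the completed *right-continuous* filtration, for which the Markov property fails at time $0$. For the natural filtration there is no obstruction.

**Theorem E.** *Let $T\subset\mathbb R$. Let $(\mu_t)_{t\in T}$ be probability measures on $\mathbb R^d$ with finite first moments, increasing in convex order. There is a martingale with marginals $\mu_t$ that is Markov in its natural filtration.*

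*Proof.* We use Strassen's theorem [St]: finitely many integrable laws on $\mathbb R^d$ that increase in convex order are the marginals of a martingale.

Put $\varphi(x)=\sqrt{1+|x|^2}$ and $m(t)=\int\varphi\,d\mu_t$. The function $m$ is nondecreasing. By strict convexity and compactness,
$$\kappa(M,\eta)=\inf\{\varphi(y)-\varphi(x)-\nabla\varphi(x)\cdot(y-x):\ |x|\le M,\ |y-x|\ge\eta\}>0.$$
Under a martingale coupling of $\mu_s$ and $\mu_t$, the nonnegative expression in braces has expectation $m(t)-m(s)$. Therefore
$$\mathbb P(|X_t-X_s|\ge\eta)\le\frac{m(t)}M+\frac{m(t)-m(s)}{\kappa(M,\eta)}.\tag{7}$$

*First suppose that $T=[0,1]$ and $m$ is continuous.* Let $K$ be the set of martingale laws in $\Pi(\mu)$. It is defined by the conditions
$$\mathbb E_P\Big[(X_t-X_s)\prod_if_i(X_{s_i})\Big]=0,\qquad s_i\le s\le t,\quad f_i\text{ bounded Borel}.$$
These are closed conditions, by Lemma 1 and truncation of $X_s$ and $X_t$. The set $K$ is nonempty by Strassen's theorem and compactness. It is stable by (4), and it satisfies (2) by (7). Theorem C gives a Markov martingale.

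*For the general case* we use the standard time change (see [BHS] for $d=1$). By (7), $\mu_t$ depends only on $m(t)$, say $\mu_t=\nu_{m(t)}$. Again by (7), $a\mapsto\nu_a$ is uniformly continuous for the Prokhorov metric on bounded subsets of $m(T)$.

Let $J$ be the convex hull of $m(T)$. Extend $\nu$ by continuity to the closure of $m(T)$ in $J$. Near any added point, the measures are dominated in convex order by a single $\mu_t$, so they are uniformly integrable. The extension thus preserves the convex order and the identity $\int\varphi\,d\nu_a=a$. Fill the remaining gaps by affine interpolation of the measures, which also preserves both properties.

If $J$ is a point, take a constant process. Otherwise, write $J$ as a union of at most countably many consecutive compact intervals. Apply the first case on each interval, and glue the resulting laws at the endpoints using Kolmogorov's theorem. By (4) and (5), the result is a Markov martingale $(Y_a)_{a\in J}$ with marginals $\nu_a$. Then $X_t=Y_{m(t)}$ is the required process. ∎

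### 6.3 A Markov superposition principle

Let $L_tf=\sum_{i,j}a^{ij}(t,\cdot)\,\partial_{ij}f+b(t,\cdot)\cdot\nabla f$ on $\mathbb R^d$, with $a,b$ Borel and $a$ symmetric nonnegative. Let $(\mu_t)_{t\in[0,1]}$ be a weakly continuous curve of probability measures solving $\partial_t\mu_t=L_t^*\mu_t$ in distributions. Assume that $|a|+|b|$ is $\mu_t\,dt$-integrable on bounded sets, and that
$$\int_0^1\!\!\int\frac{|a(t,x)|+|b(t,x)\cdot x|}{1+|x|^2}\,\mu_t(dx)\,dt<\infty.\tag{8}$$

The superposition principle is due to Ambrosio, Figalli and Trevisan. In the form proved by Bogachev, Röckner and Shaposhnikov [BRS, Theorem 1.1], it gives under these assumptions a law on $\mathcal C$ with marginals $\mu_t$ under which
$$M^f_t=f(X_t)-f(X_0)-\int_0^tL_sf(X_s)\,ds$$
is a martingale for every $f\in C_c^\infty(\mathbb R^d)$.

**Theorem F.** *Under the same assumptions, this law can be chosen Markov. In particular, when $a=0$, there is a Markov law with marginals $\mu_t$ concentrated on integral curves of $b$.*

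*Proof.* Let $K\ne\emptyset$ be the set of all such laws. Gluing preserves continuity of paths, and (4) holds on $\mathcal C$ with the same proof. Applying (4) to the increments of $M^f$ shows that $K$ is stable.

It suffices to show that $K$ is compact in $\mathcal P(\mathcal C)$. Its image in $\Pi(\mu)$ is then closed and satisfies (2), so Theorem C applies.

*Closedness.* Approximate $Lf$ in $L^1(\mu_t\,dt)$ by bounded continuous functions. This approximates $M^f_t$ in $L^1(P)$ by bounded continuous functionals of the path, uniformly over all $P$ with marginals $\mu_t$. So the martingale identities pass to weak limits.

*Tightness.* Let $V(x)=\log(1+|x|^2)$. By (8), $c=\int_0^1\!\int|L_tV|\,d\mu_t\,dt$ is finite. Let $N>N_0$, and take $f\in C_c^\infty$ equal to $V$ near the closed ball of radius $N$. Stopping $M^f$ when $|X|$ reaches $N$ gives, for every $P\in K$,
$$P\Big(\sup_t|X_t|\ge N\Big)\le\mu_0(|x|>N_0)+\frac{\log(1+N_0^2)+c}{\log(1+N^2)}.\tag{9}$$

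For any $f\in C_c^\infty$ we have $\langle M^f\rangle_t=\int_0^t2(a\nabla f\cdot\nabla f)(s,X_s)\,ds$. Put $k=|Lf|+2a\nabla f\cdot\nabla f\in L^1(\mu_t\,dt)$. For stopping times $\sigma\le\tau\le(\sigma+h)\wedge1$,
$$\mathbb E_P\int_\sigma^\tau k(s,X_s)\,ds\le w(h):=\inf_{\lambda>0}\Big(\lambda h+\int_0^1\!\!\int(k-\lambda)^+\,d\mu_s\,ds\Big),$$
and $w(h)\to0$ as $h\to0$. Hence
$$\mathbb E_P|f(X_\tau)-f(X_\sigma)|\le w(h)+\sqrt{w(h)}\qquad\text{for all }P\in K.$$
By Aldous's criterion, the laws of the continuous processes $f(X)$, for $P\in K$, are tight. Take $f$ equal to a coordinate function on a large ball and use (9). This shows that $K$ is tight.

Finally, if $a=0$ then every $M^f$ vanishes. So $X_t=X_0+\int_0^tb(s,X_s)\,ds$ almost surely. ∎
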